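\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{condition}{Condition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\UL}{\mathbb{L}}
\newcommand{\OL}{\vec{\mathbb{L}}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Percolation of words]{Percolation of words and the questions of Benjamini and Kesten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
\noindent Colour the vertices of $\Z^d$ by independent tosses of a fair coin. Can every infinite binary word be read along a self-avoiding path from the origin? Benjamini and Kesten proved in 1995 that this has positive probability for $d\ge 40$, even if the paths must be oriented. The later theorem of Nolin, Tassion and Teixeira reaches $d=3$, but it needs a large box of starting points and unoriented paths. Adapting the distributed growth condition of Dekking and Don, we show that the probability is positive exactly when $d\ge3$, and for oriented paths exactly when $d\ge 4$. More generally, on the oriented lattice with $M$ letters all words are seen as soon as every letter is supercritical, and the least possible number of starting points is $\lceil M/(d-M)\rceil$. A separate argument shows that on an oriented two-dimensional lattice some words may be seen nowhere, although every letter is supercritical.
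\end{abstract}

\section{Introduction}

In percolation of words the vertices of a lattice carry independent random letters, and one asks which infinite sequences can be read along paths. The constant sequences give ordinary site percolation, and the alternating sequence gives AB percolation. The subject goes back to work of Dekking on trees \cite{De}, and was given its present form by Benjamini and Kesten \cite{BK}.

We want to know from how many vertices of the cubic lattice one has to start in order to read \emph{all} words, and in particular when a single vertex will do. Theorem~\ref{class} in Section~\ref{sec:class} answers this for the oriented lattice and every alphabet. Theorem~\ref{fair} treats the fair coin, and replaces the dimension $40$ of \cite{BK} by the optimal values: $3$ without orientation, and $4$ with it.

On the oriented lattice with $M$ letters, the transition takes place at $m(d-M)=M$, where $m$ is the number of starting points. This is the point at which the letters can be shared out among the starting points, in the way that Dekking and Don \cite{DD} share them out among pairs of triangles in their study of random Cantor sets. The probabilistic ingredient is Theorem~\ref{large}, which says that any large set of starting points on one level will do. Section~\ref{sec:plane} shows that this can fail in two dimensions.

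\section{Words on randomly coloured lattices}

We describe the model and what is known about it, sketch the argument, and list the results on ordinary percolation that will be used.

\subsection{The model}

Let $\A=\{0,\dots,M-1\}$, $M\ge2$, with addition modulo $M$. The vertices $v$ receive independent colours $X_v\in\A$, with $\bP(X_v=a)=p_a>0$. We put
$$p:=\min_{a\in\A}p_a .$$
The \emph{fair coin} is the case $M=2$, $p=1/2$.

Let $\UL^d$ be the nearest neighbour lattice on $\Z^d$, and let $\OL^d$ be the oriented lattice, with edges $x\to x+e_j$ for $1\le j\le d$. Paths are self-avoiding, and follow the arrows if there are any. We write $p_c$ for the critical probability of site percolation on the lattice at hand.

A path $v_0,v_1,\dots$ \emph{reads} the finite or infinite word $\xi=\xi_1\xi_2\dots$ if $X_{v_i}=\xi_i$ for all $i\ge1$. The word is \emph{seen from} a set $A$ if it is read by a path with $v_0\in A$. For finite $A$, K\"onig's lemma shows that an infinite word is seen from $A$ as soon as all its prefixes are.

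The \emph{level} of $x\in\Z^d$ is $h(x)=x_1+\dots+x_d$, and $L_n=\{x:h(x)=n\}$. A word is seen \emph{upwards} from $A\subset L_n$ if the path can be chosen with $h(v_i)>n$ for all $i\ge1$. On $\OL^d$ this is no restriction. Distances and diameters refer to the maximum norm $|\cdot|$.

\subsection{The two questions}

Benjamini and Kesten ask:
\begin{itemize}
\item[(a)] Are all words seen from the origin with positive probability?
\item[(b)] Is it almost surely true that every word is seen from some vertex?
\end{itemize}
They formulate the oriented problem on the orthant $\Z_+^d$. This changes nothing below, because a finite set can be translated into the orthant together with all oriented paths from it.

\begin{theorem}\label{known}
\begin{enumerate}
\item {\rm(\cite{BK})} For the fair coin on $\OL^d$, and hence on $\UL^d$, the answer to {\rm(b)} is yes for $d\ge10$, and the answer to {\rm(a)} is yes for $d\ge40$. On $\OL^3$ the answer to {\rm(a)} is no.
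\item {\rm(\cite{NTT})} On $\UL^d$ with $d\ge3$, the answer to {\rm(b)} is yes whenever $p>p_c$.
\end{enumerate}
\end{theorem}

Part (2) had been proved earlier for words with long runs \cite{HLNS}. Question (a) has a positive answer on the close-packed square lattice \cite{KSZ}, and there are related results for long-range graphs; see \cite{GLS,CG} and their references. We know of no improvement of the bound $40$ on either cubic lattice, nor of the bound $10$ on the oriented one.

\subsection{Rough sketch of the argument}

For a single word, the coupling of Wierman \cite{Wi} compares the set of vertices that can be reached with a cluster of ordinary percolation. To treat all words at once, Nolin, Tassion and Teixeira \cite{NTT} show that a large set of reached vertices fails to spread with a probability so small that it can be summed over all prefixes. We follow this plan in Section~\ref{sec:large}, but we need it for thin starting sets, in a half-space, and for oriented paths.

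Such an argument cannot start from one vertex. The first steps have to be forced by prescribing finitely many colours, and one prescription must make the number of reached vertices grow for every word. The obvious way is to give each vertex two successors of each colour, and for that there is usually no room.

Dekking and Don \cite{DD} met the same obstacle. Their remedy is to run several processes side by side. None of them loses ground on any letter, and each of them gains on the letters for which it is responsible. Every word has a frequent letter, so one of the processes grows. We carry this over in Section~\ref{sec:DGC}, and Section~\ref{sec:few} shows that on $\OL^d$ nothing better is possible.

\subsection{Ordinary percolation}\label{sub:facts}

Let the vertices be open independently with probability $p\in(p_c,1)$, and let $d\ge3$. Call a path \emph{open} if all its vertices except possibly the first are open. A vertex $x$ is a \emph{source} if an infinite open path starts at $x$ and stays in $x+\Z_+^d$. We write $\mathbf 1=(1,\dots,1)$.

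\begin{itemize}
\item[(P1)] The probability $\theta$ that the origin is a source is positive. On $\OL^d$ this is the definition of $p_c$, and on $\UL^d$ it follows from \cite{GM}.
\item[(P2)] On $\OL^d$ there is a $\delta\in(0,1/d]$ such that, a.s.\ on the event that the origin is a source, the following holds for all large $T$. If $y\in L_T$, $|y-\frac Td\mathbf 1|\le\delta T$, and $y$ is reached by an open path from $L_0$, then $y$ is reached by an open path from the origin.
\item[(P3)] On $\UL^d$, for fixed $\kappa\in(0,1)$ and with probability tending to $1$ as $n\to\infty$, the open vertices in a cube of side $n$ form exactly one cluster of diameter at least $\kappa n$ (\cite{PP}).
\end{itemize}
Property (P2) is the shape theorem for the coupled region. It rests on \cite{BG,BGy}, and is proved for oriented site percolation in \cite{HS}. The limit shape is convex, has interior points and is invariant under permutations of the coordinates, so it contains the diagonal direction in its interior. On $\UL^d$ we put $\delta=1/d$.

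We also need the graph $\G_R$ on $\Z\times\Z_+$, with edges $(x,n)\to(y,n+1)$ for $|x-y|\le R$. Let its vertices be open with probability $q\in(p_c(\G_R),1)$. For $B\subset\Z$, let $\eta_n^B$ be the set of $y$ such that $(y,n)$ is reached by an open path from $B\times\{0\}$. The next two properties are proved in \cite{HS}; for the classical model see \cite{Du}.
\begin{itemize}
\item[(P4)] There is a $\beta>0$ such that $\bP(\eta^B\text{ dies out})\le e^{-\beta\#B}$ for finite $B$, and $\bP(\eta_t^{\{0\}}\ne\emptyset,\ \eta^{\{0\}}\text{ dies out})\le e^{-\beta t}$ for large $t$.
\item[(P5)] Let $r_n=\max\eta_n^{(-\infty,0]}$. The edge speed $\alpha(q)=\lim_n\E r_n/n$ tends to $0$ as $q\downarrow p_c(\G_R)$.
\end{itemize}
Finally we use the domination theorem of \cite{LSS}.
\begin{itemize}
\item[(P6)] Given $D$, $k$ and $q<1$, there is an $\eps>0$ such that every $k$-dependent family of events indexed by $\Z^D$, each of probability at least $1-\eps$, dominates an independent family of density $q$.
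\end{itemize}

\section{The case of few vertices}\label{sec:few}

We begin with the negative half of the classification, which holds for all values of the $p_a$. The case $m=1$, $M=2$, $d=3$ is in \cite{BK}.

\begin{proposition}\label{few}
Let $A$ be a set of $m$ vertices of $\OL^d$, where $m(d-M)<M$. Then a.s.\ some word is not seen from $A$.
\end{proposition}

\textbf{Proof.} We may assume that the levels of the points of $A$ lie in $[-H,0]$. Put $W_0=A$. Given $W_n$, let $\xi_{n+1}$ be the smallest of the least frequent colours among the successors of $W_n$, and let $W_{n+1}$ be the set of successors with that colour. Then $W_n$ is the set of endpoints of paths from $A$ that read $\xi_1\dots\xi_n$. Since $md<(m+1)M$, induction gives $\#W_n\le m$.

The set $W_n$ has its levels in $[n-H,n]$, and is determined by the colours on levels up to $n$. At most $md^{H+1}$ vertices of $L_{n+1}$ lie on oriented paths from $W_n$. Given the colours on levels up to $n$, they all have colour $0$ with probability at least $p^{md^{H+1}}$. Hence a.s.\ this happens for some $n$. Every path from $W_n$ meets $L_{n+1}$ within $H+1$ steps, so for this $n$ the word $\xi_1\dots\xi_n1^{H+1}$ is not seen from $A$.\hfill$\Box$

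\section{Words seen from large sets}\label{sec:large}

In this section $d\ge3$, the lattice is $\UL^d$ or $\OL^d$, and $p>p_c$. The three lemmas concern ordinary percolation. Words come back in Theorem~\ref{large}.

Let $T$ be a multiple of $d$. For $x\in L_{nT}$ and $y\in L_{(n+1)T}$ we write $x\leadsto y$ if there is an open path from $x$ to $y$ whose vertices after the first lie in the slab $\{nT<h\le(n+1)T\}$ and within distance $2T$ of $x$. Call $y$ a \emph{sink} if it is open and, after reversal of all arrows, starts an infinite open path in $y-\Z_+^d$. By symmetry this has probability $p\theta$.

\begin{lemma}\label{connect}
As $T\to\infty$,
$$\bP(0\text{ is a source},\ y\text{ is a sink},\ 0\not\leadsto y)\to0,$$
uniformly in $y\in L_T$ with $|y-\frac Td\mathbf 1|\le\delta T$.
\end{lemma}

\textbf{Proof.} On $\OL^d$ a sink in $L_T$ is reached by an open path from $L_0$, and an oriented path from $0$ to $y$ stays in $[0,T]^d$. So the lemma follows from (P2).

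On $\UL^d$ put $n=10\lfloor T/(1000d)\rfloor$, and consider the convex set
$$D=\{v\in[-T,T]^d:\ T/4\le h(v)\le 3T/4\}.$$
Take all cubes of side $n$, with corners in $\frac n{10}\Z^d$, that meet $D$. Their number is bounded as $T\to\infty$, and they lie in $[-2T,2T]^d\cap\{0<h\le T\}$. By (P3), with probability tending to $1$, each of these cubes and each of its subcubes of side $n/2$ with corners in the same grid has exactly one cluster of diameter at least $n/10$. Two cubes that differ by one grid step share such a subcube, so their large clusters meet. As $D$ is connected, all the large clusters are then joined inside the union of the cubes.

If $0$ is a source, follow its path until it first has level at least $T/2$. This part lies in $[0,T]^d$ and, apart from its first vertex, above level $0$. It ends with a piece in $D$ of diameter at least $n$, so it meets one of the large clusters. If $y$ is a sink, the same holds for its path, followed until it first has level at most $T/2$; this part lies in $[-T,T]^d\cap\{0<h\le T\}$. Hence $0\leadsto y$.\hfill$\Box$

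\medskip

We identify $L_{nT}$ with $\Z^{d-1}$ through the first $d-1$ coordinates of $x-\frac{nT}d\mathbf 1$, and cut it into cubes of side $b=\lfloor\delta T/(2d)\rfloor$. These \emph{blocks} are indexed by $z\in\Z^{d-1}$ in the natural way.

\begin{lemma}\label{block}
For every $\eps\in(0,\theta/2)$ there is a $K$ such that the following holds for all large $T$. Let $Q\subset L_0$ and $Q'\subset L_T$ be blocks whose indices are at distance at most $1$, and let $S\subset Q$. Then the event
$$\#\{y\in Q':\ x\leadsto y\text{ for some }x\in S\}\ge K$$
has probability at least $1-\eps$ if $\#S=K$, and at least $\theta/2$ if $\#S=1$.
\end{lemma}

\textbf{Proof.} A product measure is mixing, so the covariance of the events that $x$ and $x'$ are sources tends to $0$ as $|x-x'|\to\infty$. The number of sources in a set of $K$ vertices therefore has variance $o(K^2)$, uniformly in the set. The same is true of sinks. By Chebyshev's inequality we can choose $K$ such that any $K$ vertices include a source with probability at least $1-\eps/3$. We then choose $K'$ such that any $K'$ vertices include $K$ sinks with probability at least $1-\eps/3$.

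For large $T$, fix a set $S'$ of $K'$ vertices in $Q'$. For $x\in S$ and $y\in S'$ we have $|y-x-\frac Td\mathbf 1|\le 2db\le\delta T$. There are at most $KK'$ such pairs. By Lemma~\ref{connect}, for large $T$ we have with probability at least $1-\eps/3$ that $x\leadsto y$ for every source $x\in S$ and every sink $y\in S'$. Both bounds follow.\hfill$\Box$

\medskip

The blocks will be compared with the following process on $\Z^{d-1}$. Fix $q\in(p_c(\G_1),1)$. Given $Y_n$, each site within distance $1$ of $Y_n$ is put in $Y_{n+1}$ with probability $q$, independently. The next lemma is the place where two space directions are needed.

\begin{lemma}\label{double}
There is a $\gamma\in(0,1)$ such that for all large $N$, if $\#Y_0\ge N$ and $t=\lceil 32\sqrt N/\gamma\rceil$, then
$$\bP(\#Y_t<2N)\le e^{-\gamma N/5}.$$
\end{lemma}

\textbf{Proof.} Restricted to a line parallel to a coordinate axis, $(Y_n)$ is the process $\eta$ on $\G_1$. Choose $\gamma<\min(1,\beta/4)$ with $(1-q)^{3\gamma}\ge e^{-\beta/2}$. A set of fewer than $\gamma t$ sites dies in one step with probability at least $e^{-\beta t/2}$, so (P4) gives
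$$\bP(0<\#\eta_t^{\{0\}}<\gamma t)\le e^{-\beta t/2}.$$
If $\eta^B$ survives, then so does the process from one of the points of $B$. For large $t$ and $1\le\#B\le t$ it follows that
\begin{equation}\label{line}
\bP(\#\eta_t^B<\gamma t)\le e^{-\beta\#B}+te^{-\beta t/2}\le e^{-\gamma\#B}.
\end{equation}

We may assume that $\#Y_0=N$. Call a line parallel to $e_1$ or $e_2$ \emph{heavy} if it has more than $2\sqrt N$ points of $Y_0$, and \emph{light} if it meets $Y_0$ and is not heavy. In each direction there are fewer than $\sqrt N/2$ heavy lines, so at most $N/4$ points lie on two heavy lines. For one of the two directions, the light lines therefore carry at least $3N/8$ points.

The restrictions of the process to these light lines are independent. Say that a line \emph{succeeds} if its restricted process has at least $\gamma t$ points at time $t$. If $\sqrt N/16$ or more lines succeed, then $\#Y_t\ge2N$. Otherwise the successful lines carry at most $N/8$ points of $Y_0$, and the others carry at least $N/4$. Summing over the possible sets of successful lines and using (\ref{line}), we find
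$$\bP(\#Y_t<2N)\le(N+1)^{\sqrt N/16}e^{-\gamma N/4}\le e^{-\gamma N/5}$$
for large $N$.\hfill$\Box$

\begin{theorem}\label{large}
Consider $\UL^d$ or $\OL^d$ with $d\ge3$ and $p>p_c$. There are constants $c,C>0$ such that for every finite $A\subset L_0$
$$\bP(\text{all words are seen upwards from }A)\ge1-Ce^{-c\#A}.$$
\end{theorem}

\textbf{Proof.} Take $\eps<\theta/2$ as in (P6), for $D=d-1$, the range $k=3+16d/\delta$ and the $q$ fixed above. Take $K$ and $T$ from Lemma~\ref{block}, with $T$ so large that $b\ge\delta T/(4d)$, and put $\Lambda=(4T+1)^d$. We may assume that $\#A$ is large. Let $(U_v)$ be independent uniform variables on $[0,1]$, independent of the colours.

\smallskip
\emph{Step 1: one word.} Fix $\xi$. We construct sets $A_n\subset L_{nT}$, with $A_0=A$. Each $u\in A_n$ will be the end of a designated path from $A$, of length $\ell(u)\le n\Lambda$, which reads a prefix of $\xi$ and whose vertices after the first have levels in $[1,nT]$.

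Given $A_n$, call its vertices reached, and explore the slab $\{nT<h\le(n+1)T\}$ in $\Lambda$ rounds. In each round we test every untested vertex $v$ of the slab that can be entered in one step from a vertex reached before that round. We choose such a vertex $u$ by a fixed rule. The vertex $v$ becomes reached if
$$X_v=\xi_{\ell(u)+1}\quad\text{and}\quad U_v\le p/p_{X_v},$$
and its path is then the path of $u$ followed by $v$. Let $A_{n+1}$ be the set of reached vertices in $L_{(n+1)T}$.

No vertex is tested twice, so each test succeeds with probability $p$, whatever happened before. Thus, given the earlier slabs, $A_{n+1}$ is distributed as the set of vertices of $L_{(n+1)T}$ that are joined to $A_n$, in ordinary percolation on the slab, by an open path of length at most $\Lambda$. That set contains every $y$ with $x\leadsto y$ for some $x\in A_n$. Note also that $A_0,\dots,A_n$ depend on $\xi$ only through its first $n\Lambda$ letters.

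\smallskip
\emph{Step 2: blocks.} Let $Z_n\subset\Z^{d-1}$ be the set of indices of blocks that contain at least $K$ points of $A_n$. For each $z'$ within distance $1$ of $Z_n$, choose an index $z\in Z_n$ with $|z-z'|\le1$, and $K$ points of $A_n$ in that block. The event of Lemma~\ref{block} for these points and the block $z'$ implies $z'\in Z_{n+1}$, and has conditional probability at least $1-\eps$. These events form a $k$-dependent family, because $3+4T/b\le k$. By (P6) and induction, the process $(Z_n)$, from any time on, dominates the process $(Y_n)$ with the same initial set.

The set $A$ contains $c_1\#A$ points at mutual distance more than $4T$, where $c_1>0$ depends only on $T$ and $d$. They lie in different blocks. By Lemma~\ref{block}, each of them puts the index of its own block in $Z_1$ with probability at least $\theta/2$, independently of the others. With $N=\lceil c_1\theta\,\#A/4\rceil$, the Chernoff bound gives
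\begin{equation}\label{start}
\bP(\#Z_1<N)\le e^{-c_2\#A}.
\end{equation}
Put $n_0=1$ and $n_{j+1}=n_j+\lceil32\sqrt{2^jN}/\gamma\rceil$, so that $n_{j+1}\le C_1\sqrt{2^jN}$. Lemma~\ref{double} gives
\begin{equation}\label{stage}
\bP\big(\#Z_{n_j}\ge2^jN,\ \#Z_{n_{j+1}}<2^{j+1}N\big)\le e^{-\gamma2^jN/5}.
\end{equation}

\smallskip
\emph{Step 3: all words.} The event in (\ref{start}) involves $\Lambda$ letters of $\xi$, and the event in (\ref{stage}) involves $\Lambda n_{j+1}$ letters. The probability that one of these events occurs for some word is therefore at most
$$M^{\Lambda}e^{-c_2\#A}+\sum_{j\ge0}M^{\Lambda C_1\sqrt{2^jN}}e^{-\gamma2^jN/5}\le Ce^{-c\#A}.$$
If none occurs, then $A_{n_j}\ne\emptyset$ for every word and every $j$. So every word has arbitrarily long prefixes that are seen upwards from $A$, and K\"onig's lemma completes the proof.\hfill$\Box$

\section{Distributed growth for colourings}\label{sec:DGC}

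It remains to get from a few vertices to a large set. We do this with deterministic colourings, each of which looks after a part of the alphabet.

A \emph{rule} is a map $\sigma:\{1,\dots,d\}\to\A$. It defines the colouring
$$\chi_\sigma(x)=\sum_{j=1}^d\sigma(j)x_j\pmod M,$$
in which a step in direction $e_j$ adds $\sigma(j)$ to the colour. Let $g_a(\sigma)$ be the number of $j$ with $\sigma(j)=a$. The following is the counterpart of the distributed growth condition of \cite{DD}.

\begin{condition}\label{DGC}
The rules $\sigma_1,\dots,\sigma_m$ have \emph{distributed growth} if
\begin{itemize}
\item[(DG1)] $g_a(\sigma_i)\ge1$ for all $a\in\A$ and all $i$;
\item[(DG2)] for every $a\in\A$ there is an $i$ with $g_a(\sigma_i)\ge2$.
\end{itemize}
\end{condition}

\begin{example}\label{ex}
For $M=2$ and $d=3$, take the rules $(1,0,0)$ and $(1,1,0)$. In the colouring $x_1 \bmod 2$ there are two ways to repeat a letter and one way to change it. In the colouring $x_1+x_2\bmod 2$ it is the other way round. The first colouring gives only one oriented path for the alternating word, and the second only one for the word $000\dots$, but together they satisfy Condition~\ref{DGC}.
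\end{example}

\begin{lemma}\label{exist}
If $m(d-M)\ge M$, then there are $m$ rules with distributed growth.
\end{lemma}

\textbf{Proof.} Cover $\A$ by $m$ sets of at most $d-M$ letters each. Let $\sigma_i$ map the first $M$ directions onto $\A$, and the other $d-M$ directions onto a set that contains the $i$th of these sets.\hfill$\Box$

\medskip

An \emph{$n$-segment} is a subset of $L_n\cap\Z_+^d$ of the form
$$\{x+s(e_{j'}-e_j):\ s=0,1,\dots,\lceil n/M\rceil\},\qquad j\ne j'.$$
It has more than $n/M$ points, and there are at most $d^2(n+1)^d$ such sets.

\begin{lemma}\label{segment}
Let $\sigma_1,\dots,\sigma_m$ have distributed growth. For every word $\xi_1\dots\xi_n$ there are an $i$ and an $n$-segment $S$ such that, in the colouring $\chi_{\sigma_i}$, each point of $S$ is the end of an oriented path from the origin that reads this word.
\end{lemma}

\textbf{Proof.} Put $\xi_0=0$. The path with steps $e_{j_1},\dots,e_{j_n}$ reads the word in $\chi_\sigma$ if and only if $\sigma(j_t)=\xi_t-\xi_{t-1}$ for all $t$. Some $a\in\A$ occurs at least $\lceil n/M\rceil$ times among these $n$ increments. By (DG2) there are $i$ and $j\ne j'$ with $\sigma_i(j)=\sigma_i(j')=a$. By (DG1) there is a path that reads the word in $\chi_{\sigma_i}$ and uses $e_j$ for every increment $a$. Let $x$ be its endpoint. Replacing $s$ of these steps by $e_{j'}$ gives a path that reads the same word and ends at $x+s(e_{j'}-e_j)$.\hfill$\Box$

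\medskip

There are $M^n$ words of length $n$, but they lead to only polynomially many segments. That is why Theorem~\ref{large} can take over.

\begin{theorem}\label{grow}
Let $p>p_c$, and suppose that there are $m$ rules with distributed growth.
\begin{enumerate}
\item On $\OL^d$ there is a set of $m$ vertices from which all words are seen with positive probability.
\item On $\UL^d$, if $m=2$, all words are seen from the origin with positive probability.
\end{enumerate}
\end{theorem}

\textbf{Proof.} Condition~\ref{DGC} forces $d>M\ge2$, so Theorem~\ref{large} applies. Fix $n$ with
$$md^2(n+1)^d\,Ce^{-cn/M}<1,$$
and let $\Delta=\{x\in\Z_+^d:1\le h(x)\le n\}$.

For (1), choose $v_1,\dots,v_m\in L_0$ so far apart that the sets $v_i+\Delta$ are disjoint. Let $E$ be the event that $X_{v_i+x}=\chi_{\sigma_i}(x)$ for all $i$ and all $x\in\Delta$. Let $F$ be the event that all words are seen upwards from $v_i+S$, for all $i$ and all $n$-segments $S$. Clearly $\bP(E)>0$, and $\bP(F)>0$ by Theorem~\ref{large} and the choice of $n$. Since $F$ depends only on the colours above level $n$, the two events are independent.

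Suppose that both occur, and let $\xi$ be any word. Lemma~\ref{segment} gives $i$ and $S$ such that $\xi_1\dots\xi_n$ is read from $v_i$ to every point of $v_i+S$. From one of these points, $\xi_{n+1}\xi_{n+2}\dots$ is seen upwards. The two paths have only that point in common, so $\xi$ is seen from $v_i$.

For (2), we let the origin play both roles, by using two opposite orthants. Now $E$ is the event that $X_x=\chi_{\sigma_1}(x)$ and $X_{-x}=\chi_{\sigma_2}(x)$ for all $x\in\Delta$. The event $F$ says that, for every $n$-segment $S$, all words are seen from $S$ through $\{h>n\}$ and from $-S$ through $\{h<-n\}$. Since $x\mapsto-x$ is a symmetry of $\UL^d$, we again have $\bP(F)>0$. The events $E$ and $F$ are independent, and on $E\cap F$ every word is seen from the origin as before.\hfill$\Box$

\section{Classifying the cubic lattices}\label{sec:class}

We can now put the pieces together.

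\begin{theorem}\label{class}
Suppose that every letter has probability greater than $p_c$.
\begin{enumerate}
\item On $\OL^d$, a.s.\ all words are seen.
\item On $\OL^d$ we have $d>M$, and the least size of a set from which all words are seen with positive probability is
$$\Big\lceil\frac M{d-M}\Big\rceil.$$
In particular, the answer to {\rm(a)} is yes if and only if $d\ge2M$.
\item On $\UL^d$ the answer to {\rm(a)} is yes if $2d\ge3M$. For two letters this covers every $d\ge3$.
\end{enumerate}
\end{theorem}

\textbf{Proof.} Counting oriented paths gives $p_c(\OL^d)\ge1/d$. As $p\le1/M$, this yields $d>M$, and so $d\ge3$. Part (1) follows from Theorem~\ref{large} by letting $\#A\to\infty$. Part (2) is Proposition~\ref{few} together with Lemma~\ref{exist} and Theorem~\ref{grow}(1). In part (3) we have $2(d-M)\ge M$, so Lemma~\ref{exist} and Theorem~\ref{grow}(2) apply.\hfill$\Box$

\medskip

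The hypothesis is sharp. If $p<p_c$, then a.s.\ one of the constant words is not seen. On $\OL^d$ this is also true for $p=p_c$ (\cite{BG,BGy,HS}).

To apply the theorem to the fair coin we need a bound on $p_c$, which comes from a standard projection argument.

\begin{lemma}\label{pc4}
For $d\ge4$ we have $p_c(\OL^d)<1/2$.
\end{lemma}

\textbf{Proof.} It suffices to take $d=4$. Let the vertices be open with probability $s$, and project to $\OL^2$ by $x\mapsto(x_1+x_2,x_3+x_4)$. Level by level we accept sites of $\OL^2$, and give each of them a representative in its fibre. The origin is accepted and represents itself. If $z$ has an accepted predecessor, choose one. Its representative has exactly two successors in the fibre of $z$. We accept $z$ if one of these is open, and take that one as its representative.

Different fibres are disjoint, so the accepted sites form the cluster of the origin for percolation on $\OL^2$ with parameter $1-(1-s)^2$. All representatives are reached by open paths from the origin. By \cite{BBS}, $p_c(\OL^2)\le0.7491$. Hence $p_c(\OL^4)\le1-\sqrt{0.2509}<1/2$.\hfill$\Box$

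\begin{theorem}\label{fair}
For the fair coin, all words are seen from the origin with positive probability
\begin{enumerate}
\item on $\UL^d$ if and only if $d\ge3$;
\item on $\OL^d$ if and only if $d\ge4$.
\end{enumerate}
\end{theorem}

\textbf{Proof.} We have $p_c(\UL^d)<1/2$ for $d\ge3$ by \cite{CR}, and $p_c(\UL^d)>1/2$ for $d\le2$ by \cite{Hi}. So (1) follows from Theorem~\ref{class}(3). Part (2) follows from Lemma~\ref{pc4} and Theorem~\ref{class}(2) for $d\ge4$, and from Proposition~\ref{few} for $d\le3$.\hfill$\Box$

\section{Exceptional words in the oriented plane}\label{sec:plane}

One might expect Theorem~\ref{class}(1) to hold on every oriented lattice. We show that it fails on $\G_R$. There the reached set has only two ends, and the word can be chosen so as to push one of them back.

Fix $R$ with $p_c:=p_c(\G_R)<1/3$. Every large $R$ will do, as one sees by grouping the sites into intervals of length $\lfloor R/2\rfloor$ and calling an interval open if it contains an open site. We use three letters, with probabilities
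$$(p_0,p_1,p_2)=(p,\,p,\,1-2p),\qquad p_c<p<1/3 .$$
All three are supercritical, so each fixed word is a.s.\ seen somewhere.

For $w\in\{0,1\}^n$, let $B(w)$ be the set of $y$ such that $(y,n)$ is the end of a path from $(-\infty,0]\times\{0\}$ that reads $w$. Put $r(w)=\max B(w)$. For each $w$ this variable is distributed as $r_n$ in (P5), with $q=p$. It is integrable: it is at most $Rn$, and at least the first coordinate of the rightmost vertical column over $(-\infty,0]$ that spells $w$.

\begin{lemma}\label{push}
For all $n\ge1$,
$$\E\Big[\min_{w\in\{0,1\}^n}r(w)\Big]\le\E r_n-pn.$$
\end{lemma}

\textbf{Proof.} For $B\subset\Z$ bounded above, put $\Psi_k(B)=\E\max\eta^B_k$. We use the following observation from \cite{Du}. If $B\subset(-\infty,x)$ and $\Psi_k(B)$ is finite, then
\begin{equation}\label{edge}
\begin{split}
\Psi_k(B\cup\{x\})-\Psi_k(B)&=\E\big(\max\eta_k^{\{x\}}-\max\eta_k^B\big)^+\\
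&\ge\E\big(\max\eta_k^{\{x\}}-\max\eta_k^{(-\infty,x)}\big)^+=1.
\end{split}
\end{equation}
The last equality holds because the expectation is $\Psi_k((-\infty,x])-\Psi_k((-\infty,x))$.

Let $\cF_j$ be generated by the colours in rows $1,\dots,j$. For $w\in\{0,1\}^j$ put $V(w)=\Psi_{n-j}(B(w))$. This variable is integrable, and for $j<n$ we have $\E[V(wa)\mid\cF_j]=V(w)$ for $a=0,1$.

Let $x=r(w)+R$, the rightmost site of row $j+1$ that can be entered from $B(w)$. Condition on $\cF_j$ and on all colours in row $j+1$ except that of $x$. Let $D$ be the value of $V(w0)-V(w1)$ when $x$ has colour $2$. By (\ref{edge}), this difference is at least $D+1$ when $x$ has colour $0$, and at most $D-1$ when $x$ has colour $1$. Both cases have probability $p$, so $\E[\,|V(w0)-V(w1)|\mid\cF_j]\ge2p$. Therefore
$$\E[\min(V(w0),V(w1))\mid\cF_j]\le V(w)-p.$$
Now build a word letter by letter, always taking the letter with the smaller value of $V$. The empty word has $V=\E r_n$, and a word of length $n$ has $V=r(w)$. The lemma follows.\hfill$\Box$

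\begin{theorem}\label{plane}
If $p>p_c$ is close enough to $p_c$, then a.s.\ there is a word that is not seen from any vertex of $\G_R$.
\end{theorem}

\textbf{Proof.} By (P5) we may assume that $\alpha(p)<p/4$. Choose $n\ge6/p$ with $\E r_n\le pn/4$. By Lemma~\ref{push} and monotone convergence there is an integer $J\ge1$ such that the truncated variables $\bar r(w)=\max(r(w),-J)$ satisfy
\begin{equation}\label{drift}
\E\Big[\min_{w\in\{0,1\}^n}\bar r(w)\Big]+\E\max(r_n,-J)\le-\frac{3pn}4+\frac{pn}4+2\le-1 .
\end{equation}
The variables $\bar r(w)$ depend only on the colours in rows $1,\dots,n$ with first coordinate in $[-W,W]$, where $W=J+2Rn$.

We first show that, for a given finite interval in a given row, a.s.\ some finite word is not seen from it. We build this word $n$ letters at a time, and keep track of an interval $[l,u]$ that contains the endpoints of all paths that read it.

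Suppose that $u-l>2W$. Consider the variables $\bar r(w)$ for the half-line $(-\infty,u]$ in the current row, measured from $u$. Append a word $w$ that minimises $\bar r(w)$, chosen by a fixed rule, and replace $u$ by $u+\bar r(w)$. Replace $l$ by $l-\bar r'(w)$, where $\bar r'$ is the mirror image of $\bar r$, defined for the half-line $[l,\infty)$. The word $w$ depends only on colours within distance $W$ of $u$, and the variables $\bar r'$ only on colours within distance $W$ of $l$. So $\bar r'(w)$ is distributed as $\max(r_n,-J)$. By (\ref{drift}), the length $u-l$ decreases by at least $1$ in conditional expectation. It remains nonnegative, because it drops by at most $2J$.

If $u-l\le2W$, append $0^n$ and extend the interval by $Rn$ on both sides. In this case, with conditional probability at least $(1-p)^{2W+2R+1}$, no successor of the interval has colour $0$, and then the word built so far is not seen. By optional stopping, the second case a.s.\ occurs infinitely often. So a.s.\ we arrive at a finite word that is not seen from the original interval.

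Almost surely this holds for all finite intervals in all rows at once. Enumerate the vertices as $v_1,v_2,\dots$, and suppose that $w$ is a finite word not seen from $v_1,\dots,v_k$. The paths from $v_{k+1}$ that read $w$ end in a finite interval of one row. Append to $w$ a nonempty word that is not seen from this interval. Continuing in this way we obtain an infinite word that is seen from no vertex.\hfill$\Box$

\section{Final remarks}

Question (a) of Benjamini and Kesten is now settled for two supercritical letters on both cubic lattices in every dimension. On the oriented lattice both questions are settled for every alphabet, in terms of $p_c$. It is striking that the simple count behind Condition~\ref{DGC} gives the exact number of starting points, however close $p$ is to $p_c$.

Two points remain. For the fair coin on $\OL^3$, where \cite{BK} leaves (b) open, Theorem~\ref{class} shows that the answer is yes if and only if $p_c(\OL^3)<1/2$, and that two starting points then suffice. Simulations give $p_c(\OL^3)\approx0.4353$ (\cite{WZ}), but we have no proof of the inequality. Secondly, on $\UL^d$ we have not decided (a) for alphabets with $3M>2d$. We conjecture that for $p>p_c$ the answer there is yes precisely when $M\le d$, that is, when the origin has room for two neighbours of each colour.

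\end{document}
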